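\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}

\title[Inviscid limit with constant viscosity]{Inviscid limit of the barotropic Navier--Stokes equations with constant viscosity to small $BV$ solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

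\begin{document}

\begin{abstract}
We prove that small $BV$ solutions of the one-dimensional isentropic Euler system are inviscid limits of the compressible Navier--Stokes system with constant viscosity coefficient, for every adiabatic exponent $\gamma>1$. The same holds for the viscosities $\rho^\alpha$ with $0\le\alpha\le\gamma$. The convergence is strong, and it has an algebraic rate for well-prepared data that are constant near infinity. No uniform pointwise or $BV$ bound is imposed on the viscous solutions. This goes beyond the theorem of Chen, Kang and Vasseur \cite{CKV}, in which the viscosity degenerates at the vacuum. The proof uses a weighted relative entropy with shifts.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In the Lagrangian mass coordinate, a viscous barotropic gas in one space dimension is described by the Navier--Stokes system
\begin{equation}\label{NS}
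v_t-u_x=0,\qquad u_t+p(v)_x=\eps\Big(\frac{\mu(v)}{v}\,u_x\Big)_x,\qquad t>0,\ x\in\bbr .
\end{equation}
Here $v>0$ is the specific volume, $u$ is the velocity, and
\[
p(v)=v^{-\gamma},\qquad \mu(v)=v^{-\alpha},\qquad \gamma>1,\quad 0\le\alpha\le\gamma .
\]
The classical model has constant viscosity, that is, $\alpha=0$. For $\eps=0$ one obtains the isentropic Euler system
\begin{equation}\label{Euler}
v_t-u_x=0,\qquad u_t+p(v)_x=0 .
\end{equation}

For data of small total variation, \eqref{Euler} has global entropy solutions \cite{Glimm}, and they form an $L^1$-Lipschitz semigroup \cite{BC,Bressan}. Bianchini and Bressan \cite{BB} showed that these solutions are the limits of approximations with the artificial viscosity $\eps(v_{xx},u_{xx})$, and Bressan and Yang \cite{BY} obtained a rate. Their arguments rest on uniform $BV$ bounds, which are not known for \eqref{NS}. Whether physical viscosity selects the same solutions is a long-standing question. It was first answered for special flows, such as a single shock \cite{HL} or a rarefaction wave \cite{Xin}.

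There are two main results for general flows. For $\alpha=0$, Chen and Perepelitsa \cite{CP} proved by compensated compactness that a subsequence of viscous solutions converges to some entropy solution of finite energy. Their theorem does not identify the limit, even for small $BV$ data. Neither does the weak--$BV$ uniqueness theorem of \cite{CKrV}, or the recent trace theory of \cite{Talamini}. These concern bounded solutions, and no uniform $L^\infty$ bound is known for \eqref{NS}.

On the other hand, Chen, Kang and Vasseur \cite{CKV} identified the limit with the small $BV$ solution for a viscosity that degenerates at the vacuum. Their work builds on the contraction estimates of Kang and Vasseur \cite{KV1,KV2}, which require $0<\alpha\le\gamma\le\alpha+1$ and therefore exclude constant viscosity. See also \cite{MV} for flows with an outflow boundary, and \cite{ZZ} for the long-time stability of viscous shocks under large perturbations when $\eps$ is fixed.

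In this article we settle the case of constant viscosity, together with the whole range $0\le\alpha\le\gamma$, and we give a rate of convergence. To our knowledge no rate was known for general small $BV$ solutions, for any $\alpha$.

Our starting point is the treatment of general scalar fluxes by Kang \cite{Kang}. There the diffusion is written in the entropy variable, and the entropy is chosen so that large values of the flux are dominated by the quantity whose gradient is dissipated. After truncating that quantity, the contraction follows from a weight, a shift, and the nonlinear Poincar\'e inequality of \cite{KV1}. For \eqref{NS} we keep the physical entropy, and we adapt the truncated variable instead. It is the difference $\chi$ of the values of $p^{(\gamma+\alpha)/(2\gamma)}$, up to a constant factor, on the solution and on the shock. Its gradient is dissipated, and its square dominates large pressures.

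The terms that mix the shock with the gradient of the solution are the main difficulty. Young's inequality would leave a factor $v^{\gamma-\alpha}$, which the entropy controls only when $\gamma-\alpha\le1$. We write these terms as exact derivatives instead, and then only $\ln v$ appears near the vacuum.

Several other ingredients come from earlier work. The relative entropy method is due to Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna}, and the effective velocity goes back to Kanel' \cite{Kanel} and Bresch and Desjardins \cite{BD}. Front tracking with shifted shocks, with a weight built from the Glimm functional, was introduced in \cite{CKrV} and used for \eqref{NS} in \cite{CKV}. A one-sided bound on the shifts keeps the two families apart, as in \cite{KV3}. Control of the shifts was combined with the $L^1$ theory to get quantitative stability in \cite{CFK}. Our version of front tracking has compactly supported layers and polynomially many interactions, which gives the rate.

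\subsection{Main result}
Fix a state $U_*\in(0,\infty)\times\bbr$. We use the following facts from \cite{BC,Bressan,BB}. There is a semigroup $S_t$ of entropy solutions of \eqref{Euler}, whose domain contains every $V$ with $\|V-U_*\|_{L^\infty}+TV(V)$ small enough. Its trajectories are $L^1$-Lipschitz in time. On a step function, and for small $t$, it acts by gluing the Lax solutions of the Riemann problems. Moreover, there are constants $C$ and $\hat c$ such that, for all $L,t>0$,
\begin{equation}\label{SRS}
\|S_tV-S_tV'\|_{L^1(-L,L)}\le C\|V-V'\|_{L^1(-L-\hat ct,\,L+\hat ct)} .
\end{equation}

Let $U_0=(v_0,u_0)\in BV(\bbr)$ have limits $U_\pm$ at $\pm\infty$, and let $\hat U$ be a smooth function equal to $U_\pm$ near $\pm\infty$. A solution $(v^\eps,u^\eps)$ of \eqref{NS} is called \emph{strong} on $[0,T]$ if $v^\eps$ and $1/v^\eps$ are bounded and
\[
(v^\eps,u^\eps)-\hat U\in C([0,T];H^1(\bbr)),\qquad u^\eps_x\in L^2(0,T;H^1(\bbr)).
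\]
These bounds need not be uniform in $\eps$. Put
\[
Q(v):=\frac{v^{1-\gamma}}{\gamma-1},\qquad Q(v|\bar v):=Q(v)-Q(\bar v)+p(\bar v)(v-\bar v).
\]
We measure the initial error by
\[
\cE_0:=\int_\bbr\Big(Q(v_0^\eps|v_0)+|u_0^\eps-u_0|^2+\eps^2\big|(v_0^\eps)^{-\alpha-1}\partial_xv_0^\eps\big|^2\Big)dx .
\]

\begin{theorem}\label{thm}
Let $\gamma>1$, $0\le\alpha\le\gamma$ and $U_*\in(0,\infty)\times\bbr$. There exists $\delta_0>0$ with the following property. Assume that
\[
\|U_0-U_*\|_{L^\infty}+TV(U_0)\le\delta_0,\qquad U_0-U_\pm\in L^2(\bbr_\pm),
\]
and let $(v,u)(t)=S_tU_0$. For any $T,L>0$ there is a constant $C$ such that, for every $\eps\in(0,1]$, every strong solution of \eqref{NS} on $[0,T]$ with $\cE_0\le1$, and every $L_0\in[1,\eps^{-1/72}]$,
\begin{equation}\label{main}
\begin{aligned}
&\sup_{t\le T}\|v^\eps(t)-v(t)\|_{L^1(-L,L)}+\|u^\eps-u\|_{L^1((0,T)\times(-L,L))}\\
&\qquad\le C\Big(\sqrt{\cE_0}+\sqrt{L_0}\,\eps^{1/72}+\sum_\pm\|U_0-U_\pm\|_{L^2(\pm x>L_0)}\Big).
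\end{aligned}
\end{equation}
\end{theorem}

\begin{remark}
The choice $L_0=\eps^{-1/72}$ shows that the whole family $(v^\eps,u^\eps)$ converges to $S_tU_0$ whenever $\cE_0\to0$. Mollifying $U_0$ at scale $\eps$ gives $\cE_0=O(\eps)$. If in addition $U_0$ is constant near $\pm\infty$, then the error is $O(\eps^{1/72})$. We do not expect this exponent to be sharp.
\end{remark}

\begin{remark}
Only the inviscid datum is small. The viscous data may be arbitrarily large, or close to the vacuum, on small sets. For $\alpha=0$, global strong solutions exist for all $H^1$ data with $v_0^\eps$ bounded away from zero; see \cite{Kanel}, and \cite{MeV} for different end states and $0\le\alpha<1/2$.
\end{remark}

The convergence also holds in Eulerian variables. Define the position $y^\eps(t,x)$ by $y^\eps_x=v^\eps$, $y^\eps_t=u^\eps$ and $y^\eps(0,0)=0$. The density and the momentum are given by $(\rho^\eps,m^\eps)(t,y^\eps)=(1/v^\eps,u^\eps/v^\eps)$. Define $y$ and $(\rho,m)$ from $S_tU_0$ in the same way. By \cite{Wagner}, $(\rho,m)$ is a $BV$ entropy solution of the Eulerian system.

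\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm}, if $\cE_0\to0$ as $\eps\to0$, then $(\rho^\eps,m^\eps)\to(\rho,m)$ in $L^1_{loc}([0,T]\times\bbr)$.
\end{corollary}

In particular, for such data the limit constructed in \cite{CP} is unique and has bounded variation.

\vskip0.2cm
Section \ref{sec:pre} collects the estimates for a single wave. Section \ref{sec:thm} derives the theorem and the corollary from one functional inequality, which is proved in Section \ref{sec:prop}. The uniform energy bounds are proved in the appendix.

\vskip0.2cm
$\bullet$ {\bf Notations:} The constants $c,C>0$ depend only on $\gamma$ and $\alpha$. The constant $C'$ may also depend on $T$, $L$, $U_0$ and the number $A$ introduced below. None of them depends on $\eps$ or $L_0$. We write $\s^\pm=\max(\pm\s,0)$.

\section{Preliminaries}\label{sec:pre}

By a scaling and a Galilean transformation, which change $\eps$ by a fixed factor, we may assume that $U_*=(1,0)$. From now on $(v,u)$ is the viscous solution and $p=p(v)$. We use the parameters
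\begin{equation}\label{par}
A\gg1,\qquad \tau:=A^{-1/4},\qquad \delta:=A^{-3},\qquad \nu:=\eps^{1/72},\qquad \ell:=\nu^{34}.
\end{equation}
The number $A$ will be fixed in terms of $\gamma$ and $\alpha$ in Section \ref{sec:shift}. Then $\delta_0$ is taken much smaller than $\delta$.

\subsection{Effective velocity and uniform bounds}
We regard $v=p^{-1/\gamma}$ as a function of $p$, and set
\[
b(p):=-v'(p),\qquad k(p):=\frac1\gamma\,p^{\alpha/\gamma-1},\qquad M(p):=\frac{p^r}{r},\qquad r:=\frac{\gamma+\alpha}{2\gamma}\in\Big[\frac12,1\Big].
\]
Note that $(M')^2=\gamma k$. In terms of the effective velocity $h:=u+\eps k(p)p_x$, system \eqref{NS} reads
\begin{equation}\label{hNS}
v_t=h_x-\eps\big(k(p)p_x\big)_x,\qquad h_t+p_x=0 .
\end{equation}
Let $\mm(t):=\sup_xM(p(t,x))$. The following bounds are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:unif}
Under the assumptions of Theorem \ref{thm}, for every $t\le T$ and every bounded interval $J$,
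\begin{gather}
\int_J\big(u^2+h^2+v+Q(v)\big)dx\le C'(1+|J|),\label{unif1}\\
\eps\int_0^T\!\!\int_\bbr|M(p)_x|^2dx\,dt+\eps\int_0^T\mm^2dt\le C' .\label{unif2}
\end{gather}
\end{lemma}

By \eqref{unif1}, the estimate \eqref{main} is trivial when $\eps$ is bounded away from zero. We therefore assume that $\eps$ is as small as we need.

\subsection{Global and local estimates on the relative quantities}
Let $U=(v,h)$, and let $\bar V=(\bar v,\bar h)$ be a state with $\bar p:=p(\bar v)\in[1/2,2]$. We write $\bar b=b(\bar p)$, $\bar k=k(\bar p)$, and
\begin{gather*}
g:=h-\bar h,\qquad \vp:=p-\bar p,\qquad \chi:=M(p)-M(\bar p),\\
\eta=\eta(U|\bar V):=\frac{g^2}2+Q(v|\bar v),\qquad v(p|\bar p):=v-\bar v+\bar b\vp,\qquad Z:=Q(v|\bar v)+\chi^2 .
\end{gather*}
The change of variable $v\mapsto p$ gives
\begin{equation}\label{Qint}
Q(v|\bar v)=\int_0^\vp z\,b(\bar p+z)\,dz .
\end{equation}
To handle the viscous terms we introduce $K(p):=\int_1^pk$ and
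\[
\zeta:=K(p)-K(\bar p),\quad N_1:=\int_{\bar p}^p\big(\sqrt{k(z)}-\sqrt{\bar k}\big)^2dz,\quad N_2:=\int_{\bar p}^p(z-\bar p)k(z)\,dz .
\]

\begin{lemma}\label{lem:rel}
For all $v>0$ and $h\in\bbr$,
\begin{gather}
|g|+|v-\bar v|\le C(\sqrt\eta+\eta),\qquad \min(\chi^2,1)\le C\eta,\label{r1}\\
\min(\vp^2,|\vp|)\le Cv(p|\bar p),\qquad |K(p)|\le C(1+v+M(p)),\label{r2}\\
Z+v(p|\bar p)+\min(\vp^2,\vp)\le C\chi^2\quad\text{if }\vp\ge0,\label{r3}\\
Z+v(p|\bar p)+\vp^2\le CQ(v|\bar v)\quad\text{if }\vp\le0,\label{r4}\\
|N_1|+|\partial_{\bar p}N_1|+|N_2|+|\zeta-\bar k\vp|\le CZ .\label{r5}
\end{gather}
If $\bar V'$ is another state with pressure in $[1/2,2]$, then
\begin{equation}\label{r6}
\eta(U|\bar V')\le\eta+C|\bar V'-\bar V|(\sqrt\eta+\eta)+C|\bar V'-\bar V|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The functions $Q(v|\bar v)$, $v(p|\bar p)$ and $\chi^2$ are positive for $p\neq\bar p$ and comparable to $\vp^2$ near $p=\bar p$. The left side of \eqref{r5} is $O(\vp^2)$ there. It remains to compare the growth at the two ends.

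As $p\to\infty$, we have $Q(v|\bar v)\sim p^{1-1/\gamma}$, $v(p|\bar p)\sim p$ and $\chi^2\sim p^{2r}$, where $2r\ge1$. Since $k$ is bounded there, $N_1$, $\partial_{\bar p}N_1$ and $\zeta$ are $O(p)$. Also $N_2=O(p^{2r})$ and $K=O(p^r)$.

As $p\to0$, both $Q(v|\bar v)$ and $v(p|\bar p)$ are comparable to $v$, while $\vp$ and $\chi$ stay bounded. Since $k(z)\le1/z$ for $z\le1$, the function $K$ and the left side of \eqref{r5} are $O(\ln v)$. This proves \eqref{r1}--\eqref{r5}.

Finally, \eqref{r6} follows from \eqref{r1} and
\[
\eta(U|\bar V')=\eta+\eta(\bar V|\bar V')+(\bar p'-\bar p)(v-\bar v)-(\bar h'-\bar h)g .\qedhere
\]
\end{proof}

\subsection{Small waves and their profiles}\label{sec:waves}
A state $(v,h)$ is \emph{admissible} if $|\ln p|+|h|\le\delta$. We parametrize the Lax curves of \eqref{Euler} by the jump of $\ln p$. Thus an $i$-wave of strength $\s$, with left and right states $V_L$ and $V_R$, satisfies
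\[
\ln p_R-\ln p_L=(-1)^i\s,\qquad i=1,2 .
\]
It is a shock if $\s<0$ and a rarefaction if $\s\ge0$. We assign to it the speed
\[
s:=\frac{p_R-p_L}{h_R-h_L},
\]
which is understood as the characteristic speed if $\s=0$. For a shock this is the Rankine--Hugoniot speed. For a rarefaction it lies between the characteristic speeds of the two states. In both cases, for admissible states,
\begin{equation}\label{speed}
s=(-1)^i\sqrt\gamma+O(\delta),\qquad |s^{-2}-b(z)|\le C|\s|\quad\text{for $z$ between $p_L$ and $p_R$}.
\end{equation}

A \emph{front} is such a wave together with a position $X$. Its \emph{window} is $J=[X-\ell,X+\ell]$. We smooth it by a nondecreasing function $\theta(x)$, equal to $0$ on the left of $J$ and to $1$ on the right of $J$:
\begin{equation}\label{prof}
\ln\bar p=\ln p_L+(-1)^i\s\theta,\qquad \bar h=h_L+\frac{\bar p-p_L}{s}.
\end{equation}
If $\s>-\nu^7$, we take $\theta=\Theta((x-X)/\ell)$ for one fixed smooth function $\Theta$.

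If $\s\le-\nu^7$, we take a slightly modified viscous shock. We describe it for $i=2$. The case $i=1$ is obtained by the reflection $(x,u,h)\mapsto(-x,-u,-h)$. Write $\kappa=|\s|$, so that $\bar p=p_Le^{-\kappa\theta}$, and put
\[
G(z):=-s\big(v(z)-v_L\big)-\frac{z-p_L}{s},\qquad c_*:=\frac{\sqrt\gamma}{2}\,v''(1).
\]
The exact traveling wave of \eqref{hNS} solves $\eps\bar k\bar p_x=-G(\bar p)$. By homogeneity this is
\[
\eps\theta_x=\frac{G(\bar p)}{\kappa\bar p\bar k}=p_L^{\,n}F_\kappa(\theta),\qquad n:=\frac{\gamma-1-2\alpha}{2\gamma},
\]
with $F_\kappa$ independent of $p_L$. The function $G/s$ is the chord of $v(\cdot)$ over $[p_R,p_L]$ minus $v(\cdot)$. Hence
\begin{equation}\label{F}
F_\kappa(\theta)=\gamma c_*\kappa\,\theta(1-\theta)\big(1+O(\kappa)\big),\qquad |F_\kappa'|\le C\kappa .
\end{equation}
Let $\Theta_\kappa$ solve
\[
\Theta_\kappa'=F_\kappa(\Theta_\kappa)+\eps^3\kappa\sqrt{\Theta_\kappa(1-\Theta_\kappa)},\qquad \Theta_\kappa(0)=\tfrac12,
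\]
and continue it by the constants $0$ and $1$ once they are reached. We define
\begin{equation}\label{theta}
\theta(x):=\Theta_\kappa\big(p_L^{\,n}(x-X)/\eps\big).
\end{equation}

\begin{lemma}\label{lem:prof}
Let $\kappa\ge\nu^7$. Then $\theta\in W^{2,\infty}(\bbr)$, and $\theta_x$ is supported in $\{|x-X|\le C\eps|\ln\eps|/\kappa\}\subset J$. Moreover,
\begin{gather}
(1-C\delta)\gamma c_*\kappa\,\theta(1-\theta)\le\eps\theta_x\le C\kappa,\qquad \eps|\theta_{xx}|\le C\kappa\theta_x+C\eps^2,\label{p1}\\
\big|\big(\eps\bar k\bar p_x+G(\bar p)\big)_x\big|\le C\eps^2 .\label{p2}
\end{gather}
\end{lemma}

\begin{proof}
The bound on the support follows from \eqref{F} and
\[
\int_0^{1/2}\frac{dz}{\kappa z+\eps^3\kappa\sqrt z}\le\frac{C|\ln\eps|}{\kappa}.
\]
The first part of \eqref{p1} is immediate. Since $\eps\theta_x\le C\kappa\sqrt{\theta(1-\theta)}$, the function $\sqrt{\theta(1-\theta)}$ has Lipschitz constant at most $C\kappa/\eps$. Differentiating the equation for $\theta$ then gives the second part of \eqref{p1}. The same bound gives \eqref{p2}, because
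\[
\eps\bar k\bar p_x+G(\bar p)=-\eps^3\kappa^2p_L^{\,n}\,\bar p\bar k\sqrt{\theta(1-\theta)} .\qedhere
\]
\end{proof}

\subsection{Relative entropy method}
Let $\bar V(t,x)$ and $a(t,x)>0$ be Lipschitz and constant for large $\pm x$, with $\bar V=U_\pm$ there. From \eqref{hNS},
\[
\partial_t\eta=-(g\vp)_x+\bar p_t(v-\bar v)-\vp\bar h_x-g(\bar h_t+\bar p_x)+\eps\vp(k(p)p_x)_x .
\]
Therefore $\frac{d}{dt}\int a\eta\,dx=\int\Pi\,dx$, where
\begin{equation}\label{Pi}
\Pi:=a_t\eta+a_xg\vp+a\big[\bar p_t(v-\bar v)-\vp\bar h_x-g(\bar h_t+\bar p_x)\big]-\eps(a\vp)_xk(p)p_x .
\end{equation}
Where $a$ and $\bar V$ are locally constant, $\Pi=-\eps ak(p)p_x^2\le0$.

Consider a front with admissible states that moves with speed $\dot X=s+d$. Suppose that in its window $\bar V$ is given by \eqref{prof} and $a$ is a function of $x-X(t)$. Then
\begin{equation}\label{window}
\begin{aligned}
\int_J\Pi\,dx={}&d\int_J\Big[-a_x\eta+a\bar p_x\Big(\frac gs-(v-\bar v)\Big)\Big]dx+\int_Ja_x(g\vp-s\eta)\,dx\\
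&-\int_Ja\bar p_x\Big(s(v-\bar v)+\frac\vp s\Big)dx-\eps\int_J(a\vp)_xk(p)p_x\,dx .
\end{aligned}
\end{equation}

For a $2$-shock we use the weight $a=e^{A\kappa\theta}$. We take $\theta$ as the independent variable and write $\av f:=\int_0^1f\,d\theta=\int_Jf\theta_x\,dx$. Define
\begin{equation}\label{YBD}
\begin{aligned}
\cY&:=-A\av{a\eta}-\Big\langle a\bar p\Big(\frac gs-(v-\bar v)\Big)\Big\rangle,\\
\cB&:=A\av{a(g\vp-s\eta)}+s\av{a\bar p\,v(p|\bar p)}+A^{-1}\av Z,\\
\cD&:=c_*\av{\theta(1-\theta)\chi_\theta^2}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:window}
Let $A$ be large enough.

1) For a rarefaction front with $d=0$ and $a=1$,
\begin{equation}\label{rar}
\int_J\Pi\,dx\le C\s^3+C'\s\big(\eps\ell^{-2}+\eps\ell^{-1}\mm\big).
\end{equation}

2) For a $2$-shock with $\kappa\ge\nu^7$ and $a=e^{A\kappa\theta}$,
\begin{equation}\label{sho}
\int_J\Pi\,dx\le\kappa\big(d\cY+\cB-(1-\tau)\cD\big)+C'\eps^2(1+\mm^2).
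\end{equation}
\end{lemma}

\begin{proof}
$\bullet$ {\it Proof of \eqref{rar}.} Here $s\bar p_x=s^2\bar h_x\ge0$. By \eqref{speed} and \eqref{r2}, the third integral in \eqref{window} contributes
\[
-\int_Js\bar p_x\big(v(p|\bar p)+(s^{-2}-\bar b)\vp\big)dx\le C\s^2\int_J|\bar p_x|\,dx\le C\s^3 .
\]
The viscous term satisfies
\begin{equation}\label{viscrar}
-\eps\int_J\vp_xk(p)p_x\,dx\le\eps\int_J\bar p_xK(p)_x\,dx=-\eps\int_J\bar p_{xx}K(p)\,dx .
\end{equation}
Since $|\bar p_{xx}|\le C\s\ell^{-2}$, the claim follows from \eqref{r2} and \eqref{unif1}.

\vskip0.2cm
$\bullet$ {\it Proof of \eqref{sho}.} We have $a_x=A\kappa a\theta_x$ and $\bar p_x=-\kappa\bar p\theta_x$. Hence the first line of \eqref{window} equals $\kappa d\cY+\kappa A\av{a(g\vp-s\eta)}$.

In the second line, write $k(p)p_x=\bar k\bar p_x+\zeta_x$ and integrate the part with $\bar k\bar p_x$ by parts. Using \eqref{p2} and $G'(\bar p)=s\bar b-1/s$, we find that the second line is at most
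\[
\kappa s\av{a\bar p\,v(p|\bar p)}-\eps\int_J(a\vp)_x\zeta_x\,dx+C\eps^2\int_J|\vp|\,dx .
\]
Direct differentiation gives the two identities
\begin{align*}
\vp_x\zeta_x&=\frac1\gamma\chi_x^2-\big(\sqrt{k(p)}-\sqrt{\bar k}\big)^2p_x\bar p_x
=\frac1\gamma\chi_x^2-\bar p_x\,\partial_x(N_1)+\bar p_x^2\,\partial_{\bar p}N_1,\\
\vp\zeta_x&=\partial_x(N_2)+\bar p_x(\zeta-\bar k\vp),
\end{align*}
where $\partial_x(N_j)$ denotes the total derivative. Since $a_x$ and $\bar p_x$ vanish at the ends of $J$, it follows that
\begin{equation}\label{key}
\begin{aligned}
-\eps\int_J(a\vp)_x\zeta_x\,dx={}&-\frac\eps\gamma\int_Ja\chi_x^2\,dx-\eps\int_J\big[(a\bar p_x)_xN_1+a\bar p_x^2\,\partial_{\bar p}N_1\big]dx\\
&+\eps\int_J\big[a_{xx}N_2-a_x\bar p_x(\zeta-\bar k\vp)\big]dx .
\end{aligned}
\end{equation}
By \eqref{p1}, the first term on the right is at most $-(1-C\delta)\kappa\cD\le-(1-\tau)\kappa\cD$. By \eqref{p1} and $A\kappa\le1$,
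\[
\eps\big(|(a\bar p_x)_x|+a\bar p_x^2+|a_{xx}|+|a_x\bar p_x|\big)\le CA\kappa^2\theta_x+C\eps^2 .
\]
So, by \eqref{r5}, the other terms in \eqref{key} are at most $CA\kappa^2\av Z+C\eps^2\int_JZ\,dx$. We have $CA\kappa\le A^{-1}$ because $\kappa\le2A^{-3}$. Finally, $\int_J(Z+|\vp|)\,dx\le C'(1+\mm^2)$ by \eqref{unif1}. This proves \eqref{sho}.
\end{proof}

\section{Proofs of Theorem \ref{thm} and Corollary \ref{cor}}\label{sec:thm}

\subsection{The main proposition and the definition of the shift}\label{sec:shift}
The following inequality concerns the functionals \eqref{YBD} only. It is proved in Section \ref{sec:prop}.

\begin{proposition}\label{prop}
There are constants $\Lambda,A_0,C_0>0$, depending only on $\gamma$ and $\alpha$, such that the following holds for $A\ge A_0$. Consider a $2$-shock with admissible states. Let $v>0$ and $g$ be functions of $\theta\in(0,1)$ such that $v$ and $1/v$ are bounded, $g\in L^2$ and $\cD<\infty$. Then $\cY\le C_0/A$, and
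\begin{equation}\label{propest}
\cY\ge-\frac1A\quad\Longrightarrow\quad\cB\le(1-\tau)\cD+\frac\Lambda2\cY^2 .
\end{equation}
\end{proposition}

We now fix $A\ge A_0$ so large that Lemma \ref{lem:window} holds, that $C_0\Lambda/A\le1/2$, and that $|s|\ge3/4$ in \eqref{speed}. Let $\vartheta(z):=\min\{1,(2z-1)^+\}$. A $2$-shock will move according to
\begin{equation}\label{shift}
\dot X=s+d,\qquad d:=-\Lambda\cY+2A\,\vartheta(-A\cY)\,\cB^+ .
\end{equation}
For a given strong solution, $d$ is a bounded continuous function of $(t,X)$. By Peano's theorem, \eqref{shift} has a $C^1$ solution from any initial point, up to time $T$. Put
\[
\cG:=\frac\Lambda2\cY^2+\vartheta(-A\cY)\,\cB^+\ge0 .
\]
We claim that
\begin{equation}\label{gain}
d\cY+\cB-(1-\tau)\cD\le-\cG,\qquad |d|\le C'(\sqrt\cG+\cG),\qquad \dot X\ge\frac14 .
\end{equation}
If $\cY<-1/A$, then $\vartheta=1$ and $d\cY\le-\Lambda\cY^2-2\cB^+$. If $\cY\ge-1/A$, then $d\cY\le-\Lambda\cY^2-\vartheta\cB^+$, because $\vartheta\ne0$ only when $A\cY<-1/2$; we then apply \eqref{propest}. This proves the first inequality. The second is clear, and the third follows from $d\ge-\Lambda\cY\ge-1/2$.

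The $1$-shocks move by the reflected rule, with the weight $e^{A\kappa(1-\theta)}$. Rarefaction fronts move with $d=0$. In particular, all $1$-fronts move to the left and all $2$-fronts move to the right.

\subsection{Construction of the fronts and of the weight}\label{sec:ft}
Two waves are \emph{approaching} if they belong to the same family and one of them is a shock, or if the left one is a $2$-wave and the right one is a $1$-wave. Consider consecutive waves $\s_j$ of small total strength, and let $\cI$ be the sum of $|\s_j\s_{j'}|$ over their approaching pairs. Let $\s^{(1)},\s^{(2)}$ be the strengths in the Riemann problem between the two extreme states. Glimm's interaction estimate \cite{Glimm,Bressan}, applied by adding one wave at a time, gives
\begin{equation}\label{Glimm}
\Big|\s^{(i)}-\sum_{j\text{ in family }i}\s_j\Big|\le C_1\cI,\qquad i=1,2 .
\end{equation}
Whenever we solve a Riemann problem we produce both waves, even if a strength is zero. A rarefaction with $\s>2\nu$ is split into $\lfloor\s/\nu\rfloor$ equal fronts. Thus each family gives at most $1/\nu$ fronts, and rarefaction fronts have strength at most $2\nu$. Set $R:=\nu^{-8}$.

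\vskip0.2cm
$\bullet$ {\bf Configurations.} A configuration is a finite list of fronts, with positions $X_1<X_2<\cdots$ at mutual distance at least $2\ell$. Its leftmost state is $U_-$, and the strengths determine the other states. Let $\psi$ be the corresponding step function, and let $V_\infty$ be its rightmost state. We put
\[
\mathcal V:=\sum_j|\s_j|,\qquad \cQ:=\sum_{\text{approaching pairs}}|\s_j\s_{j'}| .
\]
For $x\le R+1$, let $\bar V$ be given by \eqref{prof} in the windows and by $\psi$ elsewhere. On the \emph{ramp} $[R+1,R+2]$ we interpolate $(\bar p,\bar h)$ between $V_\infty$ and $U_+$ with a fixed smooth increasing function. Beyond the ramp, $\bar V=U_+$.

Let $\omega_j=1-\theta_j$ for a $1$-front and $\omega_j=\theta_j$ for a $2$-front. The weight is
\begin{equation}\label{weight}
a:=\exp\Big(4C_1A\cQ+A\sum_j\s_j^-\omega_j\Big).
\end{equation}
In each window it is a constant multiple of the weight used above.

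\vskip0.2cm
$\bullet$ {\bf Initial configuration.} Choose a step function with at most $C/\nu$ jumps and total variation at most $C\delta_0$, such that:
\begin{itemize}
\item it equals $U_-$ for $x<-L_0$ and $U_+-(0,\nu^5)$ for $x>L_0$;
\item it is within $\nu$ of $U_0$ almost everywhere on $[-L_0,L_0]$.
\end{itemize}
Solve its Riemann problems. Then move the fronts by at most $C\ell/\nu$, keeping their order, so that all gaps are at least $3\ell$.

\vskip0.2cm
$\bullet$ {\bf Events.} The fronts move as in Section \ref{sec:shift} until some gap equals $2\ell$. We call this an \emph{event}. Simultaneous events are treated one at a time. Take the maximal string of consecutive fronts which contains this pair and has all its gaps at most $8\ell/\nu$. Let $X'$ and $X''$ be its first and last positions. Replace the string by the solution of the Riemann problem between its extreme states. The new $1$-fronts occupy the positions $X'-3\ell,X'-6\ell,\dots$ and the new $2$-fronts occupy $X''+3\ell,X''+6\ell,\dots$, in their natural left-to-right order. All new gaps are at least $3\ell$.

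\vskip0.2cm
$\bullet$ {\bf Deletions.} At time zero, and immediately after each event, we delete one by one the fronts with $|\s|<\nu^7$. The other fronts keep their families, strengths and positions, and the states are recomputed from the left. A deletion changes the states on its right by $O(\nu^7)$. Every front that lives for a positive time has $|\s|\ge\nu^7$.

\vskip0.2cm
We stop the construction at time $T$, or earlier if a front leaves $[-R,R]$. We will show that the latter does not happen.

\begin{lemma}\label{lem:ft}
If $\delta_0$ is small enough, the construction has the following properties.
\begin{enumerate}[(i)]
\item $\mathcal V\le C\delta_0$, all states are admissible, and $1\le a\le2$.
\item The number of fronts and the total number of deletions are at most $C/\nu$. The number of events is at most $C\nu^{-14}$.
\item On the ramp, $\bar h_x\ge0$ and $|\bar V_x|+|\bar p_{xx}|\le C\nu^5$.
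\item At an event, $a$ does not increase at any point, and $a\bar p$ does not increase at any point $x\le R+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
$\bullet$ {\it Proof of (i).} At an event, \eqref{Glimm} gives
\[
\Delta\mathcal V\le2C_1\cI,\qquad \Delta\cQ\le-\cI+2C_1\cI\,\mathcal V\le-\cI/2
\]
as long as $\mathcal V$ is small. Deletions increase neither quantity. Hence $\mathcal V+4C_1\cQ$ is nonincreasing, which proves (i). Also, the sum of $\cI$ over all events is at most $2\cQ(0)$.

\vskip0.2cm
$\bullet$ {\it Proof of (ii).} Two adjacent fronts that are not approaching are either a $1$-front followed by a $2$-front, or two rarefactions of the same family. In both cases their gap does not decrease, so it stays at least $3\ell$. Thus an event is always triggered by an approaching pair, and $\cI\ge\nu^{14}$. This bounds the number of events.

Let $\mathfrak n(\s):=\max(1,\s/\nu)$ and $\mathcal N:=\sum_j\mathfrak n(\s_j)$. The function $\mathfrak n$ is subadditive and $\nu^{-1}$-Lipschitz, and splitting a rarefaction preserves $\mathcal N$. We claim that $\Delta\mathcal N\le2C_1\cI/\nu$ at every event. If the string contains both families, this follows directly from \eqref{Glimm}. Otherwise the string contains a shock and at least one more front, and therefore
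\[
\mathfrak n\Big(\sum\s_j\Big)\le\sum\mathfrak n(\s_j)-1 .
\]
The unit saved pays for the new front of the other family, and the claim follows again. Initially $\mathcal N\le C/\nu$, and each deletion lowers $\mathcal N$ by one. This proves (ii).

\vskip0.2cm
$\bullet$ {\it Proof of (iii).} Events do not change $V_\infty$, and all the deletions together change it by $O(\nu^6)$. Hence $U_+-V_\infty=(0,\nu^5)+O(\nu^6)$.

\vskip0.2cm
$\bullet$ {\it Proof of (iv).} For $x\le R+1$, the definitions give
\[
\ln(a\bar p)=4C_1A\cQ+\ln p_--\sum_{1\text{-fronts}}\s_j+\sum_j\big((A-1)\s_j^-+\s_j^+\big)\omega_j ,
\]
where $p_-$ is the pressure of $U_-$. Let $f(\s)$ be either $A\s^-$ or $(A-1)\s^-+\s^+$. It is nonnegative, subadditive, $A$-Lipschitz, and additive under the splitting of rarefactions. We claim that $\sum_jf(\s_j)\omega_j$ increases by at most $AC_1\cI$ at every point.

If $x\le X'-\ell$, the old $1$-fronts of the string have $\omega_j(x)=1$ and the new $2$-fronts have $\omega_j(x)=0$. The new fronts therefore contribute at most $f(\s^{(1)})$, and the claim follows from \eqref{Glimm}. The case $x\ge X''+\ell$ is symmetric. At the remaining points, all the new fronts have $\omega_j(x)=0$.

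The sum of the strengths of the $1$-fronts changes by at most $C_1\cI$, and $4C_1A\,\Delta\cQ\le-2AC_1\cI$. This proves (iv).
\end{proof}

\subsection{Proof of Theorem \ref{thm} from the main proposition}
Set
\[
E(t):=\int_\bbr a\,\eta(U|\bar V)\,dx,\qquad E_*:=\cE_0+L_0\nu^2+\sum_\pm\|U_0-U_\pm\|^2_{L^2(\pm x>L_0)} .
\]
Then $\nu^2\le E_*\le C'$. Before the initial deletions,
\[
\|U_0-\bar V(0)\|^2_{L^2}\le C\big(E_*+\nu^{10}R+\ell\nu^{-2}\big)\le CE_* .
\]
Hence \eqref{r6} gives $E(0)\le CE_*$.

\vskip0.2cm
\noindent{\it Step 1: between events.}
On the ramp, $a$ is constant and $\bar V$ does not depend on $t$. Since $\bar h_x\ge0$, we have $-\vp\bar h_x\le\bar p\,\bar h_x$. Using \eqref{Pi}, \eqref{unif1} and the computation \eqref{viscrar}, we see that the ramp contributes at most $C'\nu^5(1+\eps\mm)$ to $\dot E$. For the windows we use Lemma \ref{lem:window} and \eqref{gain}. Elsewhere $\Pi\le0$. Recalling \eqref{par}, we obtain
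\[
\dot E+\sum_{\text{shocks}}|\s_j|\cG_j\le C'\big(\nu^2+\nu^{38}\mm+\eps^2\nu^{-1}\mm^2\big).
\]
By \eqref{unif2}, the integral of the right side over $[0,T]$ is at most $C'\nu^2$.

\vskip0.2cm
\noindent{\it Step 2: events.}
Denote the quantities after the event by a prime. The function $\bar V$ changes only on an interval $J^*$ of length at most $C\ell\nu^{-2}$. Outside $J^*$ the integrand of $E$ does not increase, since $a'\le a$. On $J^*$,
\[
a'\eta(U|\bar V')-a\eta(U|\bar V)\le(a'-a)\Big(\frac{h^2}2+Q(v)\Big)+(a'\bar p'-a\bar p)\,v+C(1+|h|).
\]
By Lemma \ref{lem:ft}(iv), the first two terms on the right are nonpositive. This sign is needed, because $v$ and $h^2$ may concentrate on $J^*$. By \eqref{unif1},
\[
\Delta E\le C'|J^*|^{1/2}\le C'\nu^{16}.
\]
All the events together therefore add at most $C'\nu^2$ to $E$.

\vskip0.2cm
\noindent{\it Step 3: deletions.}
A deletion changes the states of the other fronts by $O(\nu^7)$. By \eqref{theta}, it dilates each shock profile by a factor $1+O(\nu^7)$. Lemma \ref{lem:prof} gives $|(x-X_j)\,\partial_x\theta_j|\le C|\ln\eps|$, so $\theta_j$ changes by at most $C\nu^7|\ln\eps|$. It follows that
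\[
a'\le(1+\nu)a,\qquad |\bar V'-\bar V|\le C\nu^7|\ln\eps|\,\one_{\{|x|\le R+2\}} .
\]
By \eqref{r6} and Young's inequality,
\[
E'\le(1+C\nu)E+C\nu^{13}|\ln\eps|^2R\le(1+C\nu)E+C\nu^3 .
\]
There are at most $C/\nu$ deletions. Combining this with Steps 1 and 2, we get, up to the stopping time,
\begin{equation}\label{Ebound}
E(t)+\int_0^t\sum_{\text{shocks}}|\s_j|\cG_j\,dt'\le C'E_* .
\end{equation}
By \eqref{gain} and the Cauchy--Schwarz inequality,
\begin{equation}\label{dbound}
\int_0^t\sum_{\text{shocks}}|\s_j||d_j|\,dt'\le C'\sqrt{E_*} .
\end{equation}
Since $|\s_j|\ge\nu^7$, and an event increases $\max_j|X_j|$ by at most $3\ell/\nu$, we deduce that
\[
\max_j|X_j|\le L_0+C'\nu^{-7}+C\nu^{-15}\ell<R .
\]
Thus the construction reaches time $T$.

\vskip0.2cm
\noindent{\it Step 4: comparison with the semigroup.}
Fix $t\le T$ and consider the curve $t'\mapsto S_{t-t'}\psi(t')$ in $L^1(-L,L)$. Between events it is Lipschitz. By \eqref{SRS} and the semigroup property, its speed is at most
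\[
C\liminf_{z\downarrow0}\frac{\|\psi(t'+z)-S_z\psi(t')\|_{L^1}}{z}\le C\sum_{\text{shocks}}|\s_j||d_j|+C\sum_{\text{rarefactions}}\s_j^2 ;
\]
see \cite[Theorem 2.9]{Bressan}. The last sum is at most $C\nu$. By \eqref{SRS}, the curve jumps by at most $C\ell\nu^{-2}$ at an event and by at most $C'\nu^7$ at a deletion. At time zero, $\psi$ is within $C'\sqrt{E_*}$ of $U_0$ in $L^1(-L-\hat cT,L+\hat cT)$. Together with \eqref{dbound} and Lemma \ref{lem:ft}(ii), this gives
\[
\|\psi(t)-S_tU_0\|_{L^1(-L,L)}\le C'\sqrt{E_*} .
\]
Moreover, $\|\bar V-\psi\|_{L^1(-L,L)}\le C\ell$. By \eqref{r1} and \eqref{Ebound}, we conclude that
\begin{equation}\label{vh}
\sup_{t\le T}\|(v,h)(t)-S_tU_0\|_{L^1(-L,L)}\le C'\sqrt{E_*} .
\end{equation}

\vskip0.2cm
\noindent{\it Step 5: the velocity.}
On $\{v\le2\}$ we have $|u-h|=\eps k(p)|p_x|\le C\eps|M(p)_x|$. By \eqref{unif2}, this set contributes at most $C'\sqrt\eps$ to the norm of $u-h$ in $L^1((0,T)\times(-L,L))$. At each time, the set $\{v>2\}$ has measure at most $CE(t)$. By \eqref{unif1} and the Cauchy--Schwarz inequality, it contributes at most $C'\sqrt{E_*}$. With \eqref{vh}, this proves \eqref{main}. \qed

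\subsection{Proof of Corollary \ref{cor}}
We restore the superscript $\eps$. The function $y^\eps(t,\cdot)$ is determined by its derivative $v^\eps(t)$ and by
\[
\int_0^1y^\eps(t,x)\,dx=\int_0^1y^\eps(0,x)\,dx+\int_0^t\!\!\int_0^1u^\eps\,dx\,dt' .
\]
Theorem \ref{thm} therefore gives $y^\eps\to y$ locally uniformly.

Let $w^\eps$ be either $1$ or $u^\eps$, and let $f^\eps$ be, respectively, $\rho^\eps$ or $m^\eps$. Write $[z]:=\operatorname{sgn}(z)|z|^{1/2}$. For $\phi\in C_c([0,T]\times\bbr)$,
\begin{align*}
\iint[f^\eps]\,\phi\,dy\,dt&=\iint[w^\eps]\sqrt{v^\eps}\,\phi(t,y^\eps)\,dx\,dt,\\
\iint[f^\eps]^2\phi\,dy\,dt&=\iint|w^\eps|\,\phi(t,y^\eps)\,dx\,dt .
\end{align*}
The functions $\phi(t,y^\eps)$ are supported in a fixed bounded set. By Theorem \ref{thm}, both right sides converge to the corresponding expressions for $S_tU_0$. Hence $[f^\eps]$ converges strongly in $L^2_{loc}$, and $f^\eps$ converges in $L^1_{loc}$. \qed

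\section{Proof of Proposition \ref{prop}}\label{sec:prop}

\subsection{Ideas of proof}
We follow the plan of \cite{KV1,Kang}, with $\chi$ as the truncated variable. The lower bound on $\cY$ makes $\av\eta$ of order $A^{-2}$, so $|\chi|$ exceeds $\tau$ only on a small set. On that set, large volumes have a favorable sign, and large pressures are absorbed by $\cD$ thanks to \eqref{r3}. On the complement, a Taylor expansion reduces the problem to the following inequality of Kang and Vasseur.

\begin{lemma}[{\cite[Proposition 3.3]{KV1}}]\label{lem:poin}
For every $M_0>0$ there is $\delta_1\in(0,1)$ such that the following holds. If $w\in L^2(0,1)$ satisfies $\av{w^2}\le M_0$ and $\av{\theta(1-\theta)w_\theta^2}<\infty$, then
\[
(1+\delta_1)\av{w^2}+\frac23\av{w^3}+\delta_1\av{|w|^3}\le\frac1{\delta_1}\av{w^2+2w}^2+(1-\delta_1)\av{\theta(1-\theta)w_\theta^2} .
\]
\end{lemma}

Recall that the constants $c,C$ do not depend on $A$. By \eqref{par} and \eqref{speed},
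\[
a=1+O(A^{-2}),\quad \bar p=1+O(\delta),\quad s=\sqrt\gamma+O(\delta),\quad s^{-2}=\bar b+O(\delta).
\]
We set
\begin{gather*}
W:=A\chi,\qquad I:=\av{\theta(1-\theta)W_\theta^2},\qquad e:=g-\frac\vp s,\\
\Omega:=\{|\chi|>\tau\},\qquad w:=A\max\{-\tau,\min\{\chi,\tau\}\},\qquad \Gamma:=A^2\av{\eta\one_\Omega+e^2\one_{\Omega^c}} .
\end{gather*}
Thus $A^2\cD=c_*I$. We write $A^2\cB=\av{\mathfrak B}$, where
\[
\mathfrak B:=A^3a(g\vp-s\eta)+A^2sa\bar p\,v(p|\bar p)+AZ .
\]
We will also use the identity
\begin{equation}\label{square}
g\vp-s\eta=-\frac s2e^2+s\Big(\frac{\vp^2}{2s^2}-Q(v|\bar v)\Big).
\end{equation}

By \eqref{r1}, for large $A$,
\[
\cY\le-A\av\eta+C\av{\sqrt\eta+\eta}\le-\frac A2\av\eta+\frac CA .
\]
This proves the upper bound on $\cY$. From now on we assume that $\cY\ge-1/A$. Then the same inequality and \eqref{r1} give
\begin{equation}\label{small}
A^2\av\eta\le C,\qquad \av{w^2}\le M_0,\qquad \Gamma\le C,\qquad |\Omega|\le CA^{-3/2},
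\end{equation}
where $M_0$ depends only on $\gamma$ and $\alpha$.

\subsection{Truncation of the large values of $|\chi|$}

\begin{lemma}\label{lem:large}
For $A$ large enough,
\begin{equation}\label{large}
\av{\mathfrak B\one_\Omega}+\av{(w^2+|w|^3)\one_\Omega}\le C\tau I-cA^{11/4}\av{\eta\one_\Omega} .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{small} and \eqref{r1}, there is $\theta_0\in[1/4,3/4]$ with $|W(\theta_0)|\le C$. On $\Omega$ we have $|W|>A^{3/4}\ge2|W(\theta_0)|$. The Cauchy--Schwarz inequality then gives
\[
W(\theta)^2\le4I\,\Big|\int_{\theta_0}^\theta\frac{dz}{z(1-z)}\Big|\le4I\big(2+|\ln(\theta(1-\theta))|\big),\qquad\theta\in\Omega .
\]
Since $|\Omega|\le CA^{-3/2}$, it follows that
\begin{equation}\label{W24}
\av{W^2\one_\Omega}\le CA^{-3/2}(\ln A)\,I,\qquad \av{W^4\one_\Omega}^{1/2}\le CA^{-3/4}(\ln A)\,I .
\end{equation}
On $\Omega$ we have $w^2+|w|^3\le2A^{3/4}W^2$. Hence the second term on the left of \eqref{large} is at most $C\tau I$. We also note that $|\vp|\ge c\tau$ on $\Omega$.

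\vskip0.2cm
$\bullet$ {\it Large pressures: $\chi>\tau$.} By \eqref{r3}, we have $\vp\le C\chi^2/\tau$ and
\[
\mathfrak B\le-cA^3\eta+C\tau^{-1}A|g|\,W^2+CW^2 .
\]
Since $A^2\av{g^2}\le C$, the estimates \eqref{W24} show that the integral of the last two terms over $\Omega$ is at most $CA^{-1/2}(\ln A)I\le C\tau I$.

\vskip0.2cm
$\bullet$ {\it Large volumes: $\chi<-\tau$.} The function $b$ is decreasing, and $b(\bar p+z)\ge(1+c\tau)\bar b$ for $\vp\le z\le\vp/2$. Hence \eqref{Qint} gives $Q(v|\bar v)\ge(1+c\tau)\bar b\vp^2/2$. Since $\delta\ll\tau$, it follows from \eqref{square} and \eqref{r4} that
\[
g\vp-s\eta\le-ce^2-c\tau Q(v|\bar v)\le-c\tau\eta .
\]
By \eqref{r4}, the other terms of $\mathfrak B$ are at most $CA^2\eta$. Therefore $\mathfrak B\le-cA^{11/4}\eta$ on this set, which completes the proof.
\end{proof}

\subsection{Expansion near the shock}
On $\Omega^c$ we have $w=W$, $|\vp|\le C\tau$ and $\vp=\chi(1+O(\tau))$. By \eqref{Qint} and Taylor's formula,
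\[
Q(v|\bar v)=\frac{\bar b}2\vp^2-\frac{v''(1)}3\vp^3\big(1+O(\tau)\big),\qquad v(p|\bar p)=\frac{v''(1)}2\vp^2\big(1+O(\tau)\big).
\]
Inserting this into \eqref{square}, and using $A\delta\le\tau$, we obtain
\[
\mathfrak B\le c_*\Big(w^2+\frac23w^3\Big)+C\tau(w^2+|w|^3)-cA^3e^2\qquad\text{on }\Omega^c .
\]
Together with Lemma \ref{lem:large}, this yields
\begin{equation}\label{Bfinal}
A^2\cB\le c_*\Big\langle w^2+\frac23w^3\Big\rangle+C\tau\big(\av{w^2+|w|^3}+I\big)-cA^{3/4}\Gamma .
\end{equation}

Next we expand $\cY$. On $\Omega^c$,
\[
\eta=\frac{\chi^2}\gamma\big(1+O(\tau)\big)+O\big(|e\chi|+e^2\big),\qquad \frac gs-(v-\bar v)=\frac{2\chi}\gamma\big(1+O(\tau)\big)+O(|e|).
\]
On $\Omega$, by \eqref{r1}, the integrand of $A\cY$ and the function $w^2+2w$ are both bounded by $C(A^2\eta+A\sqrt\eta)$. Using \eqref{small} and the Cauchy--Schwarz inequality, we find
\[
\big|\gamma A\cY+\av{w^2+2w}\big|\le C\big(\tau\av{w^2}^{1/2}+\Gamma^{1/2}\big).
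\]
Consequently,
\begin{equation}\label{Yfinal}
\av{w^2+2w}^2\le2\gamma^2A^2\cY^2+C\big(\tau^2\av{w^2}+\Gamma\big).
\end{equation}

\subsection{Conclusion}
Let $\delta_1$ be the constant of Lemma \ref{lem:poin} for the number $M_0$ in \eqref{small}. It does not depend on $A$. Since $w$ is a truncation of $W$, we have $\av{\theta(1-\theta)w_\theta^2}\le I$. Combining Lemma \ref{lem:poin} with \eqref{Bfinal} and \eqref{Yfinal}, we get
\begin{align*}
A^2\cB\le{}&\frac{2\gamma^2c_*}{\delta_1}A^2\cY^2+\big(c_*(1-\delta_1)+C\tau\big)I\\
&-\Big(c_*\delta_1-C\tau-\frac{C\tau^2}{\delta_1}\Big)\av{w^2+|w|^3}-\Big(cA^{3/4}-\frac C{\delta_1}\Big)\Gamma .
\end{align*}
For $A$ large enough, the second line is nonpositive and the coefficient of $I$ is at most $c_*(1-\tau)$. Dividing by $A^2$ gives \eqref{propest} with $\Lambda=4\gamma^2c_*/\delta_1$. \qed

\appendix
\section{Proof of Lemma \ref{lem:unif}}\label{app}

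As in \cite{MeV,CP}, we compare the solution with a reference state that is fixed in the Eulerian frame. Let $y(t,x)$ satisfy $y_x=v$, $y_t=u$ and $y(0,0)=0$. Let $(\tilde v,\tilde u)(y)$ be smooth, with values near $(1,0)$, and equal to $U_\pm$ for $\pm y\ge1$. Put $\tilde p=p(\tilde v)$, and denote $d/dy$ by a prime. For $f\in\{u,h\}$, define
\[
H_f(t):=\int_\bbr\Big(\frac{(f-\tilde u)^2}2+Q(v|\tilde v)\Big)dx .
\]
The interval $\Sigma(t):=\{x:|y(t,x)|\le1\}$ satisfies $\int_\Sigma v\,dx=2$. Since $Q(v|\tilde v)\ge c$ on $\{v<1/2\}$, we have $|\Sigma|\le C(1+H_u)$. In the same way, $|\Sigma(0)|\le C(1+\cE_0)$. Since $0\in\Sigma(0)$, it follows that $H_u(0)+H_h(0)\le C'$.

Using \eqref{NS}, \eqref{hNS} and $h-u=\eps k(p)p_x$, and integrating by parts, we obtain
\begin{align*}
\dot H_h+\eps\int_\bbr k(p)p_x^2\,dx&=\int_\Sigma\mathcal R_h\,dx,\\
\dot H_u+\eps\int_\bbr v^{-\alpha-1}u_x^2\,dx&=\int_\Sigma\big(\mathcal R_u+\eps v^{-\alpha}u_x\tilde u'\big)dx,
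\end{align*}
where
\[
\mathcal R_f:=-(f-\tilde u)\,u\,\tilde u'-(p-\tilde p)\,v\,\tilde u'+\tilde p'\,(\tilde uv-u\tilde v).
\]
Since $0\le\alpha\le\gamma$, we have $pv+v^{1-\alpha}\le C(1+v+Q(v|\tilde v))$. Moreover,
\[
\eps v^{-\alpha}|u_x\tilde u'|\le\frac\eps2v^{-\alpha-1}u_x^2+C\eps v^{1-\alpha}.
\]
Adding the two identities and using $k(p)p_x^2=|M(p)_x|^2/\gamma$, we get
\[
\frac d{dt}(H_u+H_h)+\frac\eps\gamma\int_\bbr|M(p)_x|^2dx\le C(1+H_u+H_h).
\]
Gronwall's inequality gives \eqref{unif1} and the first bound in \eqref{unif2}.

Since $H_u\le C'$, every interval of length $C'$ contains a point where $Q(v|\tilde v)\le1$. At such a point $p\le C$. Therefore
\[
\mm^2\le C+C'\int_\bbr|M(p)_x|^2dx,
\]
which gives the second bound in \eqref{unif2}. \qed

\end{document}
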